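\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{A Marcinkiewicz Type Theorem for Curved Singularities and Discontinuous Radial Multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Marcinkiewicz type theorem for Schur multipliers that are indexed by surfaces and singular along a curved hypersurface. The range of exponents is optimal up to an endpoint. It follows that there are radial Fourier multipliers, bounded on $L^p(\R^2)$ for all $\frac43\le p\le 4$, whose symbols are discontinuous away from the origin. This settles a question of M. de la Salle in the plane. We also obtain a Littlewood--Paley decomposition into annuli that accumulate at the unit circle.
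\end{abstract}

\section{Introduction}

Let $\sigma$ be a bounded function on a product of two sets $X\times Y$. Any finite families $(a_i)$ in $X$ and $(b_j)$ in $Y$ give rise to a Schur multiplier
\[
x=(x_{ij})\longmapsto \sigma\circ x=(\sigma(a_i,b_j)x_{ij}).
\]
We write $\|\sigma\|_{M_p}$ for the supremum of the norms of these maps on the Schatten class $S^p$. Points may be repeated, so this is a completely bounded norm.

Symbols that are singular along the diagonal are covered by the H\"ormander--Mikhlin theorem of \cite{CGPT} and by the Marcinkiewicz theorem of Chuah, Liu and Mei \cite{CLM}. Much less is known when the singular set is a curved hypersurface. The basic examples are radial Fourier multipliers, and the symbols $m(\langle a,b\rangle)$ on spheres that appear in the work of Lafforgue and de la Salle on higher rank lattices \cite{LS}. A jump across such a hypersurface is impossible for $p\neq2$, by Fefferman's ball multiplier theorem \cite{Fe71} and its extension in \cite{PST}. In \cite{dlS}, de la Salle asked whether every discontinuity is impossible.
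\begin{quote}
\emph{If a radial Fourier multiplier is bounded on $L^p(\R^d)$, $d\ge2$, for some $p\ne2$, must its symbol be continuous away from the origin?}
\end{quote}
He obtained necessary conditions that fall just short of continuity, and he related the question to the Kakeya conjecture. The corresponding regularity problem on spheres is raised in \cite{Pa}.

In the plane the answer is yes for $p\notin[\frac43,4]$; see Section \ref{sec:counter}. Inside this range, the sufficient conditions that we know of (\cite{CS72,Co77,CGT,Se88}) force continuity. Two recent works concern the same borderline. Carbery and Seeger \cite{CS26} found sharp $L^4$ bounds for mollified disc multipliers. The preprint \cite{SL3} constructs compactly supported continuous symbols on $SL_3$ that tend to $1$ and are uniformly bounded Schur multipliers for $\frac43\le p\le4$. A bounded family of continuous symbols does not by itself produce a discontinuous one. For that, one has to add up infinitely many oscillations of the same size.

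We show that the answer is no for $d=2$, in the whole range $\frac43\le p\le4$. Let $m\in C^{10}(\R\setminus\{0\})$ be supported in $[-\frac12,\frac12]$, and put $m(0)=0$. With $I_j=\{t\in\R:2^{-j-2}\le|t|\le2^{-j}\}$, set
\[
v_j(m)=\sup_{t,t'\in I_j}|m(t)-m(t')|+\sum_{r=1}^{10}\sup_{t\in I_j}|t^rm^{(r)}(t)|.
\]
For $1\le q<\infty$, let
\begin{equation}\label{Vq}
\|m\|_{V_q}=\|m\|_\infty+\sup_{N\ge1}N^{1-\frac1q}\Big(\sum_{N\le j<2N}v_j(m)^q\Big)^{\frac1q}.
\end{equation}
For $q=1$ this is a Marcinkiewicz condition in the variable $\log\frac1{|t|}$. The condition gets stronger as $q$ grows, but it never forces $m$ to have a limit at $0$.

\begin{theorem}\label{thm:main}
Let $X,Y$ be smooth surfaces and let $\omega\in C_c^\infty(X\times Y)$. Let $\Phi:X\times Y\to\R$ be smooth, and assume that
\begin{equation}\label{curv}
\det\begin{pmatrix}0&\nabla_b\Phi\\ \nabla_a\Phi&\nabla_a\nabla_b\Phi\end{pmatrix}\ne0\quad\text{wherever }\Phi(a,b)=0.
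\end{equation}
If $\frac43\le p\le4$ and $|\frac1p-\frac12|<1-\frac1q$, then
\[
\|\omega\, m(\Phi)\|_{M_p}\le C_{\Phi,\omega,p,q}\|m\|_{V_q}.
\]
\end{theorem}

Thus $q>\frac43$ gives the full range of $p$. The estimate fails if $p\notin[\frac43,4]$, and it fails if $|\frac1p-\frac12|>1-\frac1q$.

Fix an even smooth function $0\le\chi\le1$ that is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$.

\begin{corollary}\label{cor:radial}
Let $m(t)=\chi(2t)\exp(i\log\log\frac1{|t|})$. Then $m(|\xi|^2-1)$ is a bounded Fourier multiplier on $L^p(\R^2)$ for all $\frac43\le p\le4$. This symbol has no limit at the unit circle, from either side. There is also a radial multiplier, bounded for the same $p$, that is discontinuous on a dense family of circles.
\end{corollary}

For $N\ge1$, define
\begin{equation}\label{pi}
W_N(t)=\frac1N\sum_{N\le j<2N}\chi(2^jt),\qquad \pi_N=W_{2N}-W_{4N}.
\end{equation}
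Then $\pi_N$ is supported in $2^{-8N}\le|t|\le2^{-2N}$. For $n\ge0$, let $P_n$ be the Fourier multiplier with symbol $\pi_{2^n}(|\xi|^2-1)$, and let $P_{-1}$ have symbol $1-W_2(|\xi|^2-1)$.

\begin{corollary}\label{cor:LP}
For $\frac43\le p\le4$ and $f\in L^p(\R^2)$,
\[
\|f\|_p\simeq\Big\|\Big(\sum_{n\ge-1}|P_nf|^2\Big)^{\frac12}\Big\|_p.
\]
\end{corollary}

One step of our proof (Lemma \ref{lem:low}) parallels the idea of \cite{CLM}, also used in \cite{CGPT}, that a Schur multiplier has one presentation acting from the left and another acting from the right. The squares $G^*G$ and $GG^*$ of its output are each estimated with the presentation that suits them, after a summation by parts. In our setting $m(\Phi)$ is essentially a right multiplication on a small set of rows, and a left multiplication on a small set of columns. The curvature condition says that every term of $\tr(GG^*GG^*)$ involves two nearby rows or two nearby columns. So we can choose the presentation term by term.

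Several ideas are borrowed. The geometric fact just mentioned is the biorthogonality of Fefferman and C\'ordoba \cite{Fe73,Co77}. Summing over thin annuli in $\ell^4$ is in the spirit of Seeger \cite{Se96}. The telescoping of fourth powers of Schatten norms is modelled on the work of Kova\v c \cite{Ko} and Durcik \cite{Du}. The bootstrap in Proposition \ref{prop:l4} is of Cotlar type, as in \cite{MR}. Proposition \ref{prop:sum} is an analogue of the localization theorems of Carbery \cite{Ca} and Seeger \cite{Se88}.

Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the corollaries in Section \ref{sec:circle}. Section \ref{sec:disc} discusses the hypotheses. The question for $d\ge3$ is not settled here.

\section{Preliminaries}

\begin{lemma}\label{lem:smooth}
Let $A\subset\R^2$ be a square of side $\rho$. Suppose that $\rho^{|\gamma|}|\partial_a^\gamma\sigma(a,b)|\le1$ for $|\gamma|\le3$, all $b$, and all $a$ in the concentric double of $A$. Then the restriction of $\sigma$ to $a\in A$ has $M_p$-norm $\lesssim1$ for $1\le p\le\infty$.
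\end{lemma}

\begin{proof}
Multiply by a cutoff and expand in a Fourier series in $a$. On $A$ we get $\sigma(a,b)=\sum_{\nu\in\Z^2}e^{i\pi\nu\cdot a/\rho}c_\nu(b)$ with $|c_\nu(b)|\lesssim(1+|\nu|)^{-3}$. Each term acts by left and right multiplication with diagonal matrices.
\end{proof}

\begin{lemma}\label{lem:curv}
In local coordinates, every zero of $\Phi$ has a neighborhood $\Omega_1\times\Omega_2$, a product of discs of diameter at most $1$, such that
\[
|a-c|\,|b-d|\lesssim\max\{|\Phi(a,b)|,|\Phi(c,b)|,|\Phi(c,d)|,|\Phi(a,d)|\}
\]
for all $a,c\in\Omega_1$ and $b,d\in\Omega_2$.
\end{lemma}

\begin{proof}
At the given zero, \eqref{curv} says that both gradients are nonzero and that $\nabla_a\nabla_b\Phi(e,e')\ne0$ for unit vectors $e\perp\nabla_a\Phi$ and $e'\perp\nabla_b\Phi$. Let $\delta$ be the maximum in the statement. We may assume that $|a-c|$ and $|b-d|$ exceed a large multiple of $\delta$. If the discs are small, the direction of $a-c$ is then close to $\pm e$, and that of $b-d$ is close to $\pm e'$. Integrating the mixed Hessian gives
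\[
4\delta\ge|\Phi(a,b)-\Phi(c,b)+\Phi(c,d)-\Phi(a,d)|\gtrsim|a-c|\,|b-d|.\qedhere
\]
\end{proof}

By a partition of unity and Lemma \ref{lem:smooth}, it suffices to bound $m(\Phi)$ on such a product $\Omega_1\times\Omega_2$. We may also assume that $\Phi$ is defined on $\R^2\times\R^2$ with bounded derivatives. From now on, rows $a,c$ run through a finite family in $\Omega_1$ and columns $b,d$ through a finite family in $\Omega_2$. Implicit constants do not depend on these families. Every statement has a transposed version, with rows and columns exchanged.

If $T$ is a set of rows, of columns, or of entries, then $z_T$ denotes the restriction of the matrix $z$ to $T$. On matrices indexed by pairs of rows, let $\Delta_k$ be the projection onto the entries with
\[
2^{-k-1}<|a-c|\le2^{-k}.
\]
We use the same notation for pairs of columns.

A \emph{grid} is a translate of the dyadic grid of $\R^2$ or $\R$. Its cells of \emph{level} $r$ have side $2^{-r}$. Given a grid, $\cE_r$ denotes the conditional expectation onto the matrices that are block diagonal for the squares of level $r$. A \emph{random grid} is translated uniformly over a dyadic cell larger than all the scales in use. The probability that $a$ and $c$ lie in the same square of level $r$ is $\kappa_r(a-c)$, where
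\[
\kappa_r(\alpha)=(1-2^r|\alpha_1|)_+(1-2^r|\alpha_2|)_+ .
\]
The function $\kappa_r$ is positive definite and vanishes for $|\alpha|>2^{1-r}$. A set of diameter $\rho$ is cut at level $r$ with probability at most $2^{r+1}\rho$. In particular $1-\kappa_r(\alpha)\le2^{r+1}|\alpha|$.

For bounded functions $f,h$ on $\R^2$, consider the form
\[
\Lambda[f,h](z^1,z^2,z^3,z^4)=\sum_{a,b,c,d}f(a-c)h(b-d)\,z^1_{ab}\overline{z^2_{cb}}\,z^3_{cd}\overline{z^4_{ad}} .
\]
If $h=1$, it can be computed from the products $z^1z^{2*}$ and $z^3z^{4*}$. If $f=1$, it can be computed from $z^{4*}z^1$ and $z^{2*}z^3$.

\begin{lemma}\label{lem:bi}
Suppose that $z^1,\dots,z^4$ vanish where $|\Phi|>2^{-N}$, and let $\lambda\le N/4$. On these matrices,
\[
\Lambda[1,1]=\Lambda[\kappa_\lambda,1]+\Lambda[1,\kappa_\lambda]-\Lambda[\kappa_\lambda,\kappa_\lambda]+O\Big(2^{-N/4}\prod_i\|z^i\|_4\Big).
\]
\end{lemma}

\begin{proof}
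If $h$ is a character, there is a diagonal unitary $U$ with
\[
\Lambda[f,h]=\sum_{a,c}f(a-c)(z^1Uz^{2*})_{ac}(z^3U^*z^{4*})_{ca}.
\]
Hence $|\Lambda[f,\hat\mu]|\le\|f\|_\infty\|\mu\|\prod\|z^i\|_4$ for every finite measure $\mu$. The same holds with the two arguments exchanged.

Put $u=1-\kappa_\lambda$ and $\zeta(\alpha)=\chi(2^{N/2}|\alpha|)$. We have to bound $\Lambda[u,u]$. By Lemma \ref{lem:curv},
\[
\Lambda[u,u]=\Lambda[\zeta u,u]+\Lambda\big[(1-\zeta)u,\;u1_{\{|\beta|\le C2^{-N/2}\}}\big].
\]
In each term, one argument is $O(2^{-N/4})$ uniformly, and the other is the Fourier transform of a measure of bounded mass.
\end{proof}

A \emph{tiling} is a family $\cT$ of pairwise disjoint sets $A\times B$, where $A$ is a set of rows and $B$ a set of columns. It need not cover all entries. Set
\[
e(\cT,z)=\sum_{T\in\cT}\|z_T\|_4^4 .
\]
Write $\cT'\prec\cT$ if each tile of $\cT'$ lies in a tile of $\cT$. Interpolation between $S^2$ and $S^\infty$ gives
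\begin{equation}\label{mono}
e(\cT',z)\le e(\cT,z)\le\|z\|_4^4\qquad\text{if }\cT'\prec\cT .
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $N_0$ be a large power of $2$, depending only on $\Phi$. A finite set $\cN$ of integers $N\ge N_0$ is \emph{sparse} if the ratio of any two consecutive elements is at least $2^{10}$.

\subsection{A bilinear estimate}

Call $\Theta\in C^{10}(\R^2)$ \emph{admissible} if it is supported in $[-1,1]^2$, its $C^{10}$ norm is bounded by a fixed constant, and
\[
h(s):=\Theta(s,0)=\Theta(0,-s)
\]
for all $s$, with $h$ constant on $[-\frac14,\frac14]$. Define
\[
Q_j^\Theta(x,y)_{ac}=\sum_b\Theta\big(2^j\Phi(a,b),2^j\Phi(c,b)\big)\,x_{ab}\overline{y_{cb}} .
\]

\begin{proposition}\label{prop:bil}
Let $\cN$ be sparse and let $0<\varepsilon\le1$. Suppose that for each $N\in\cN$ we are given
\begin{itemize}
\item[i)] an integer $l_N$ with $|l_N|\ge\varepsilon N-1$;
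\item[ii)] a set $\cK_N$ of integers $k\ge0$ with $\varepsilon N-2\le k\le30N$ and $N\le k+l_N\le50N$, and admissible functions $\Theta_{N,k}$;
\item[iii)] a partition $\cP_N$ of the columns. Either all $\cP_N$ are trivial, or each is the partition by squares of some level in $[\varepsilon N-1,N]$ of one fixed grid.
\end{itemize}
Then
\[
\sum_{N\in\cN}\sum_{k\in\cK_N}\sum_{P\in\cP_N}\big\|\Delta_kQ^{\Theta_{N,k}}_{k+l_N}(x_P,y_P)\big\|_2^2
\lesssim\min\Big(\#\cN,\log\frac2\varepsilon\Big)\|x\|_4^2\|y\|_4^2 .
\]
\end{proposition}

\begin{proof}
By polarization and homogeneity we may assume that $x=y=z$ and $\|z\|_4=1$. Fix an integer $C_0\ge1$ with $2^{-C_0}\|\nabla\Phi\|_\infty\le\frac14$. We treat separately the $N$ with $l_N>-C_0$ (first case) and those with $l_N\le-C_0$ (second case).

Take three independent random grids: one for the rows, one for the columns, and one on $\R$. In the second case the column grid is not used, and ``column square'' means the set of all columns.

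\medskip\noindent{\it Step 1. The tilings.}
Let $L$ be a large integer constant. Fix $N$, and write $l=l_N$ and $j=k+l$. For $\min\cK_N\le k\le\max\cK_N+L+2$ we construct a tiling $\cT_k$.

In each column square $\tau$ of level $l-L$, choose a column $b_\tau$. Let $\hat a$ be the center of the row square of level $100N$ containing $a$. Given $\tau$, partition the rows according to the square of level $k-L$ containing $a$ and the interval of level $j-2L$ containing $\Phi(\hat a,b_\tau)$. For each class $A$ and each $P\in\cP_N$, take the tile
\[
A\times\{b\in\tau\cap P:\ |\Phi(a,b)|\le2^{-j}\text{ for some }a\in A\}.
\]
Then $\cT_{k+1}\prec\cT_k$. Since
\begin{equation}\label{mixed}
|\Phi(a,b)-\Phi(c,b)-\Phi(a,b_\tau)+\Phi(c,b_\tau)|\le C|a-c|\,|b-b_\tau|,
\end{equation}
we have $|\Phi|\le C2^{2L-j}$ on each tile.

Suppose $2^{-k-1}<|a-c|\le2^{-k}$. By Lemma \ref{lem:curv}, the columns $b$ with $|\Phi(a,b)|,|\Phi(c,b)|\le2^{-j}$ form a set of diameter at most $C2^{-l}$. If this set meets $\tau$, then \eqref{mixed} gives $|\Phi(\hat a,b_\tau)-\Phi(\hat c,b_\tau)|\le C2^{L-j}$. So with probability $1-O(2^{-L})$, the set lies in a single $\tau$, and $a,c$ belong to the same class for this $\tau$. Fix $L$ so that this probability is at least $\frac12$. With $\Theta=\Theta_{N,k}$ we obtain
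\begin{equation}\label{pad}
\sum_P\|\Delta_kQ_j^\Theta(z_P,z_P)\|_2^2\le2\,\E\sum_{T\in\cT_k}\|\Delta_kQ_j^\Theta(z_T,z_T)\|_2^2 .
\end{equation}
From now on the grids are fixed.

\medskip\noindent{\it Step 2. Splitting the symbol.}
The function $\Theta(s,s')-h(s-s')$ vanishes on both axes. Expand it in a Fourier series on the square $|s|,|s'|\le C2^{2L}$, after multiplying by a cutoff. For some constant $\gamma>0$ this gives
\begin{equation}\label{split}
\Theta(s,s')=h(s-s')+\sum_{\mu,\mu'\in\Z}c_{\mu\mu'}\psi_\mu(s)\overline{\psi_{\mu'}(s')},\qquad\psi_\mu(s)=e^{i\gamma\mu s}-1,
\end{equation}
with $|c_{\mu\mu'}|\lesssim(1+|\mu|+|\mu'|)^{-10}$. Consider the linear map
\[
z\longmapsto\big(\psi_\mu(2^j\Phi)\circ z_T\big)_{N\in\cN,\ k\in\cK_N,\ T\in\cT_k}.
\]
Different pairs $(N,k)$ have different $j$. Also $|\psi_\mu(s)|\lesssim|\mu s|$, and $2^j|\Phi|\lesssim1$ on the tiles. Summing a geometric series, we see that the map has norm $\lesssim|\mu|$ from $S^2$ to $\ell^2(S^2)$.

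On a tile, write $\Phi(a,b)=\Phi(a,b_\tau)+(\Phi(a,b)-\Phi(a,b_\tau))$. The first term depends only on $a$. All $a$-derivatives of the second are $O(2^{-l})$. By Lemma \ref{lem:smooth}, the map has norm $\lesssim|\mu|^3$ from $S^\infty$ to $\ell^\infty(S^\infty)$.

It therefore has norm $\lesssim|\mu|^2$ from $S^4$ to $\ell^4(S^4)$. By the inequalities of H\"older and Minkowski, the series in \eqref{split} contributes $O(1)$ to the sum of \eqref{pad} over all $N$ and $k$.

There remains the symbol $h(2^j(\Phi(a,b)-\Phi(c,b)))$ with $|a-c|\le2^{-k}$. In the second case it is constant. In the first case its $b$-derivatives of order $r\le10$ are $O(2^{lr})$. For fixed $a,c$ we expand it in a Fourier series in $b\in\tau$. Let $U_\nu$, $\nu\in\Z^2$, be the diagonal unitary with entries $\exp(i\pi2^{l-L}\nu\cdot b)$. By Cauchy--Schwarz, the remaining contribution of $N$ is at most a constant times
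\begin{equation}\label{Sigma}
\sum_\nu(1+|\nu|)^{-10}\,\Sigma_{N,\nu},\qquad
\Sigma_{N,\nu}=\sum_{k\in\cK_N}\sum_{T\in\cT_k}\|\Delta_k(z_TU_\nu z_T^*)\|_2^2 .
\end{equation}
In the second case only $\nu=0$ is present.

\medskip\noindent{\it Step 3. Telescoping.}
Stack $zU_\nu$ on top of $z$, to get a matrix $\tilde z$ in which every row index occurs twice. Then $z_TU_\nu z_T^*$ is a corner of $\tilde z_T\tilde z_T^*$. Splitting the rows of $T$ into classes lowers $\|\tilde z_T\|_4^4$ by the squared $S^2$ norm of the off-diagonal blocks of $\tilde z_T\tilde z_T^*$. Rows with $|a-c|>2^{-k-1}$ lie in different classes at step $k+L+2$. Together with \eqref{mono}, this gives
\begin{equation}\label{tele}
\sum_{T\in\cT_k}\|\Delta_k(z_TU_\nu z_T^*)\|_2^2\le e(\cT_k,\tilde z)-e(\cT_{k+L+2},\tilde z).
\end{equation}

To compare different $N$, we use tilings $\cS_r$, $r\in\Z$, that do not depend on $N$. Let $A$ be the set of rows in a square of level $r$. Let $B$ be a column square of level $r$, intersected with a square of level $r$ of the grid in iii) if there is one. The tiles of $\cS_r$ are the sets
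\[
A\times\{b\in B:\ |\Phi(a,b)|\le2^{-r}\text{ for some }a\in A\}.
\]
We have $\cS_{r+1}\prec\cS_r$. With $r_N=\lfloor\varepsilon N\rfloor-L-2C_0-2$, we also have $\cS_{100N}\prec\cT_k\prec\cS_{r_N}$. Summing \eqref{tele} over $k$ yields
\[
\Sigma_{N,\nu}\le(L+2)\big(e(\cS_{r_N},\tilde z)-e(\cS_{100N},\tilde z)\big).
\]
For any tile,
\[
\|\tilde z_T\|_4^4=\|U_\nu^*z_T^*z_TU_\nu+z_T^*z_T\|_2^2\le4\|z_T\|_4^4 .
\]
On a tile of $\cS_{100N}$ the entries of $U_\nu$ vary by $O(|\nu|2^{-N})$. On such a tile, therefore, $\|\tilde z_T\|_4^4\ge(4-C|\nu|2^{-N})\|z_T\|_4^4$. Hence
\[
\Sigma_{N,\nu}\lesssim e(\cS_{r_N},z)-e(\cS_{100N},z)+|\nu|2^{-N}.
\]
The numbers $e(\cS_r,z)\in[0,1]$ decrease with $r$. Since $\cN$ is sparse, each point lies in $O(\log\frac2\varepsilon)$ of the intervals $[r_N,100N]$, and of course in at most $\#\cN$ of them. Summing \eqref{Sigma} over $N$ finishes the proof.
\end{proof}

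We will also need an averaged form. Let $0<\eta\le1$ and $\eta\le\rho\le30$, and assume that $\eta N\ge2$ on $\cN$. Let the $\cP_N$ satisfy iii) with $\varepsilon=\eta$. Let $|w_{N,j}|\le K/N$, with $w_{N,j}=0$ unless $N\le j\le10N$, and let the $\Theta_{N,j}$ be admissible. Then, with $k$ ranging over $[\eta N-2,30N]$,
\begin{equation}\label{avg}
\sum_{N,k,P}\Big\|\Delta_k\sum_{j\in J_{N,k}}w_{N,j}Q_j^{\Theta_{N,j}}(x_P,y_P)\Big\|_2^2\lesssim(K\rho)^2\log\frac2\eta\;\|x\|_4^2\|y\|_4^2
\end{equation}
for any sets $J_{N,k}\subset[k-\rho N,k+\rho N]$. Indeed, substitute $j=k+\lfloor\theta N\rfloor$, and write the inner sum as $N$ times an integral over $|\theta|\le2\rho$. Then apply Minkowski's inequality and Proposition \ref{prop:bil} with $\varepsilon=\min(\eta,|\theta|)$.

\subsection{Blocks}

A \emph{bump} is a function of $C^{10}$ norm at most $1$ that is supported in $[-1,1]$ and constant on $[-\frac14,\frac14]$. For $K\ge1$ and $N\ge N_0$, an \emph{$(N,K)$-block} is a function
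\[
M(t)=\sum_{j=N}^{10N}w_j\varphi_j(2^jt),\qquad M(0)=0,\quad\sum_j|w_j|\le1,\quad|w_j|\le\frac KN,
\]
where the $\varphi_j$ are bumps. It is supported in $2^{-10N-2}\le|t|\le2^{-N}$, and $|M^{(r)}|\le2^{10Nr}$ for $0\le r\le10$.

\begin{lemma}\label{lem:one}
If $M$ is an $(N,K)$-block, then $\|M(\Phi)\circ x\|_4\lesssim K^{1/4}\|x\|_4$.
\end{lemma}

\begin{proof}
Put $z_j=\varphi_j(2^j\Phi)\circ x$. Since $\|w\|_{\ell^{4/3}}\le(K/N)^{1/4}$, it suffices to show that $\sum_j\|z_jz_j^*\|_2^2\lesssim N\|x\|_4^4$. Writing $\varphi_j=\varphi_j(0)\chi+(\varphi_j-\varphi_j(0)\chi)$, we may assume that $\varphi_j=\chi$ or that $\varphi_j(0)=0$. Then $\Theta=\varphi_j\otimes\overline{\varphi_j}$ is admissible, and $z_jz_j^*=Q_j^\Theta(x,x)$.

Apply Proposition \ref{prop:bil}, with $\cN=\{N\}$ and $\varepsilon=1/N$, to each of the $O(N)$ values of $j-k$. This bounds $\sum_j\sum_{0\le k\le30N}\|\Delta_k(z_jz_j^*)\|_2^2$ as required. The other entries of $z_jz_j^*$ have $|a-c|\le2^{-30N}$. They contribute at most $2\,\E\sum_A\|(z_j)_A\|_4^4$, where $A$ runs through the row squares of level $20N$ of a random grid. This is $\lesssim\|x\|_4^4$ by Lemma \ref{lem:smooth} and \eqref{mono}.
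\end{proof}

For the rest of this subsection, $\cN$ is sparse, $M_N$ is an $(N,K)$-block for each $N\in\cN$, and $g_N=M_N(\Phi)\circ x$. The next lemma uses that, on a small set of rows, a block acts from the right.

\begin{lemma}\label{lem:low}
For every grid, $\big\|\sum_N\cE_{20N}(g_Ng_N^*)\big\|_2\lesssim\|x\|_4^2$, uniformly in $K$.
\end{lemma}

\begin{proof}
For a row square $A$ of level $20N$ with center $a_A$, let $D_A$ be the diagonal matrix with entries $M_N(\Phi(a_A,b))$. Define $\tilde g_N$ by $(\tilde g_N)_A=x_AD_A$, and put $u_N=g_N-\tilde g_N$. Lemma \ref{lem:smooth} gives $\|(u_N)_A\|_4\lesssim2^{-10N}\|x_A\|_4$. Thus $\|\cE_{20N}(u_Nu_N^*)\|_2\lesssim2^{-20N}\|x\|_4^2$. Since $g_Ng_N^*\le2\tilde g_N\tilde g_N^*+2u_Nu_N^*$, it suffices to bound
\[
s=\sum_Ns_N,\qquad s_N=\cE_{20N}(\tilde g_N\tilde g_N^*).
\]

Let $A$ have level $20N'$, and for $N\le N'$ let $A_N\supset A$ have level $20N$. If the entry of $D_{A_N}$ at $b$ is nonzero, then $2^{-10N-3}\le|\Phi(a_A,b)|\le2^{1-N}$. These ranges are disjoint, so $\sum_{N\le N'}D_{A_N}D_{A_N}^*\le1$. It follows that
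\[
\cE_{20N'}\Big(\sum_{N\le N'}s_N\Big)\le\cE_{20N'}(xx^*).
\]
Therefore
\[
\|s\|_2^2\le2\sum_{N'}\tr\Big(s_{N'}\sum_{N\le N'}s_N\Big)\le2\tr(s\,xx^*)\le2\|s\|_2\|x\|_4^2.\qedhere
\]
\end{proof}

Set
\[
H=\max_{\epsilon_N=\pm1}\Big\|\sum_N\epsilon_Ng_N\Big\|_4,\qquad
J=\Big(\|x\|_4^4+\sum_N\|g_N\|_4^4\Big)^{\frac14},
\]
and let $G=\sum_Ng_N$ and $F_N=\sum_{N'>N}g_{N'}$. Note that $\|F_N\|_4\le H$.

\emph{In Proposition \ref{prop:bil} and in \eqref{avg}, we may replace $y$ by $g_N$ or by $F_N$ in the $N$-th term, and $\|y\|_4$ by $H$.} For $g_N$ this follows by convexity, because $g_N$ is the average of $\epsilon_N\sum_{N'}\epsilon_{N'}g_{N'}$ over all signs. For $F_N$ it follows from
\[
Q_j^\Theta(x,F_N)=Q_j^\Theta(x,G)-Q_j^\Theta(x,g_N),\qquad j\ge N.
\]

\begin{proposition}\label{prop:sum}
We have $H\lesssim\log(2K)\,J$.
\end{proposition}

\begin{proof}
Write $\ell=\log(2K)$. There are $O(\ell)$ elements $N\le N_0K$ in $\cN$, and we remove them by the triangle inequality. After changing the signs of the blocks, we may assume that $H=\|G\|_4$. We may also assume that $H\ge J$.

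Put $\eta=1/(4K)$. For given $N$, write $g=g_N$, $F=F_N$ and
\[
\lambda=\lfloor\eta N\rfloor,\qquad D=\sum_{\lambda-1\le k\le30N}\Delta_k .
\]
Let $P$ run through the column squares of level $\lambda$ of a random grid, the same grid for all $N$. The entries of $gF^*$ and $F^*g$ vanish on pairs at distance at most $2^{-15N}$, because $g$ lives on $|\Phi|\ge2^{-10N-2}$ and $F$ on $|\Phi|\le2^{-1024N}$. Define
\begin{align*}
\mathsf h_N&=\|D(FF^*)\|_2^2+\|D(F^*F)\|_2^2+\E\sum_P\|D(F_PF_P^*)\|_2^2,\\
\mathsf p_N&=\E\sum_P\|g_PF_P^*\|_2^2,\\
\mathsf q_N&=\|g\|_4^4+\|gF^*\|_2^2+\|F^*g\|_2^2 .
\end{align*}
We claim that
\begin{equation}\label{claim}
\sum_N\mathsf h_N\lesssim\ell H^4,\qquad\sum_N(\mathsf p_N+\mathsf q_N)\lesssim\ell J^2H^2 .
\end{equation}

\noindent{\it The terms $\mathsf h_N$.}
For $0\le k\le30N$ we have $FF^*=Q_{k+11N}^{\chi\otimes\chi}(G,G)$, and likewise after restriction to $P$. So the first bound follows from Proposition \ref{prop:bil}, with $\varepsilon=\eta$, and from its transposed version.

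\medskip\noindent{\it The terms $\mathsf p_N$.}
We pass to the column presentation,
\[
\mathsf p_N=\sum_{b,d}\kappa_\lambda(b-d)(g^*g)_{db}(F^*F)_{bd}.
\]
Outside the entries selected by $D$, we have $\kappa_\lambda-\kappa_{20N}=O(2^{-10N})$. Hence
\[
\mathsf p_N\le\E\tr\big(\cE_{20N}(g^*g)F^*F\big)+\|g\|_4^2\,\mathsf h_N^{1/2}+C2^{-10N}J^2H^2 .
\]
The separation of supports gives $\cE_{20N}(F^*(G-F))=0$, and so $\cE_{20N}(F^*F)\le\cE_{20N}(G^*G)$. We may therefore replace $F^*F$ by $G^*G$ in the first term. The transposed Lemma \ref{lem:low} and Cauchy--Schwarz now give $\sum_N\mathsf p_N\lesssim\ell J^2H^2$.

\medskip\noindent{\it The terms $\mathsf q_N$.}
By symmetry it suffices to treat $gF^*$. The function
\[
\Theta_j(s,s')=\varphi_j(s)\chi(s')+\chi(s)\varphi_j(-s')-\varphi_j(0)\chi(s)\chi(s')
\]
is admissible, and it equals $\varphi_j(s)$ when $|s'|\le\frac14$. Thus
\[
gF^*=\sum_{0\le k\le30N}\sum_jw_j\Delta_kQ_j^{\Theta_j}(x,F)=Z+Z',
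\]
where $Z$ collects the terms with $j\le k+2\lambda$. Decompose $g_PF_P^*=Z_{(P)}+Z'_{(P)}$ in the same way.

By Lemma \ref{lem:curv}, the columns that contribute to a given entry of $Z'$ form a set of diameter $O(2^{-2\lambda})$. Since $\lambda$ is large, this set lies in a single $P$ with probability at least $\frac12$. Therefore
\[
\|Z'\|_2^2\le2\,\E\sum_P\|Z'_{(P)}\|_2^2\le4\mathsf p_N+4\,\E\sum_P\|Z_{(P)}\|_2^2 .
\]
It remains to show that $\sum_N\|Z\|_2^2$ and $\sum_{N,P}\|Z_{(P)}\|_2^2$ are $\lesssim\ell\|x\|_4^2H^2$. Only $k\ge N/2$ occur in $Z$. For the terms with $k-\lambda\le j\le k+2\lambda$, the bound is \eqref{avg} with $\rho=2\eta$.

Suppose that $N\le j<k-\lambda$. If $|a-c|\le2^{-k}$ and $F_{cb}\ne0$, then $|\Phi(a,b)|\le C2^{-k}\le\frac142^{\lambda-k}$. Hence
\[
\Delta_kQ_j^{\Theta_j}(x,F)=\varphi_j(0)\,\Delta_kQ_{k-\lambda}^{\chi\otimes\chi}(x,F).
\]
Since $\sum|w_j|\le1$, these terms are covered by Proposition \ref{prop:bil} with $l_N=-\lambda$. This proves \eqref{claim}.

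\medskip
Expanding $\|(F+g)(F+g)^*\|_2^2$, we find
\begin{equation}\label{expand}
\|F+g\|_4^4-\|F\|_4^4\le4\,\big|\Lambda[1,1](g,F,F,F)\big|+C\mathsf q_N .
\end{equation}
Apply Lemma \ref{lem:bi} to $(g,F,F,F)$. The three resulting forms are
\begin{align*}
\Lambda[\kappa_\lambda,1]&=\sum_{a,c}\kappa_\lambda(a-c)(gF^*)_{ac}(FF^*)_{ca},\\
\Lambda[1,\kappa_\lambda]&=\sum_{b,d}\kappa_\lambda(b-d)(F^*g)_{db}(F^*F)_{bd},\\
\Lambda[\kappa_\lambda,\kappa_\lambda]&=\E\sum_P\sum_{a,c}\kappa_\lambda(a-c)(g_PF_P^*)_{ac}(F_PF_P^*)_{ca}.
\end{align*}
Only entries selected by $D$ contribute to them. Thus
\[
\big|\Lambda[1,1](g,F,F,F)\big|\lesssim(\mathsf p_N+\mathsf q_N)^{1/2}\mathsf h_N^{1/2}+2^{-N/4}JH^3 .
\]
The left side of \eqref{expand} sums over $N$ to $H^4$. By \eqref{claim} and $J\le H$, we conclude that $H^4\lesssim\ell JH^3$.
\end{proof}

\subsection{End of the proof}

In this subsection $N$ runs through powers of $2$. The function $\pi_N$ of \eqref{pi} is a fixed multiple of an $(N,1)$-block.

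\begin{proposition}\label{prop:l4}
We have $\sum_{N\ge N_0}\|\pi_N(\Phi)\circ x\|_4^4\lesssim\|x\|_4^4$.
\end{proposition}

\begin{proof}
It suffices to sum over a sparse set. Let $g=g_N=\pi_N(\Phi)\circ x$. Define $H,J,\lambda,D$ as above, with $K=1$. We apply Lemma \ref{lem:bi} to four copies of $g$. The form $\Lambda[\kappa_\lambda,\kappa_\lambda]$ is nonnegative, since it is an average of sums $\sum_T\|g_T\|_4^4$. The error term can be absorbed because $N_0$ is large. Outside the entries selected by $D$ we have $\kappa_\lambda\le2\kappa_{20N}$. Hence
\[
\|g\|_4^4\lesssim\|D(gg^*)\|_2^2+\E\|\cE_{20N}(gg^*)\|_2^2+\text{the transposed terms}.
\]
The matrices $\cE_{20N}(gg^*)$ are positive. By Lemma \ref{lem:low}, their squared norms add up to $O(\|x\|_4^4)$.

For the first term we sum by parts. Write $g=\sum_jw_j\chi_j\circ x$, where $\chi_j=\chi(2^j\Phi)$, the $w_j$ are real, and $|w_j|\le1/N$. Put $c_j=\sum_{i<j}w_i$, so that $|c_j|\le1$. Since $\chi_i\chi_j=\chi_i$ for $i>j$,
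\[
\sum_{i>j}w_i\chi_i\circ x=\chi_j\circ g-c_j\chi_j\circ x-w_j\chi_j^2\circ x .
\]
With $Q_j=Q_j^{\chi\otimes\chi}$, it follows that
\[
gg^*=\sum_jw_j\Big(Q_j(x,g)+Q_j(x,g)^*-2c_jQ_j(x,x)+w_jQ_j^\Theta(x,x)\Big).
\]
Here $\Theta=\chi\otimes\chi-\chi\otimes\chi^2-\chi^2\otimes\chi$ is admissible. Now \eqref{avg}, with $\eta=\frac14$ and $\rho=30$, gives
\[
\sum_N\|D(gg^*)\|_2^2\lesssim\|x\|_4^2H^2+\|x\|_4^4 .
\]
Altogether $J^4\lesssim\|x\|_4^2H^2+\|x\|_4^4$. Proposition \ref{prop:sum} gives $H\lesssim J$, and so $J\lesssim\|x\|_4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M_N$ be $(N,K)$-blocks, for finitely many $N\ge4N_0$. On the support of $M_N$ we have
\[
\pi_{N/4}+\pi_{N/2}+\pi_N+\pi_{2N}+\pi_{4N}=W_{N/2}-W_{16N}=1.
\]
Lemma \ref{lem:one} and Proposition \ref{prop:l4} therefore give $\sum_N\|M_N(\Phi)\circ x\|_4^4\lesssim K\|x\|_4^4$. Split the $N$ into ten sparse sets and apply Proposition \ref{prop:sum}. We find that $\sum_NM_N(\Phi)$ has norm $\lesssim K^{1/4}\log(2K)$ on $S^4$. It has norm $\lesssim1$ on $S^2$. Put $\gamma_p=|\frac1p-\frac12|$. By interpolation and duality,
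\begin{equation}\label{blocks}
\Big\|\sum_NM_N(\Phi)\Big\|_{M_p}\lesssim K^{\gamma_p}\log(2K),\qquad\tfrac43\le p\le4 .
\end{equation}

Now let $\|m\|_{V_q}\le1$, and write
\[
m=m(1-W_{8N_0})+\sum_{N\ge4N_0}m\pi_N .
\]
The first term is handled by Lemma \ref{lem:smooth}. On a given finite matrix, only finitely many of the other terms are nonzero.

Fix $N$ and put $f=m\pi_N$, so that $v_j(f)\lesssim v_j(m)+1/N$. Define
\[
f_j(t)=f(t)\big(1-\chi(2^jt)\big)+f(2^{-j})\chi(2^jt).
\]
Then $f_{2N-1}=0$ and $f_{8N}=f$. Moreover
\[
f_{j+1}(t)-f_j(t)=\big(f(t)-f(2^{-j})\big)\chi(2^jt)-\big(f(t)-f(2^{-j-1})\big)\chi(2^{j+1}t).
\]
This has the form $w_j\varphi_j(2^jt)$, with $\varphi_j$ a bump and $0\le w_j\lesssim v_j(f)$. Thus
\[
f(t)=\sum_{2N-1\le j<8N}w_j\varphi_j(2^jt),\qquad\sum_jw_j^q\lesssim N^{1-q}.
\]
Let $E_0=\{j:Nw_j\le1\}$, and let $E_i=\{j:2^{i-1}<Nw_j\le2^i\}$ for $i\ge1$. Then $\sum_{j\in E_i}w_j\lesssim2^{-i(q-1)}$. Set
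\[
f_{N,i}(t)=\sum_{j\in E_i}w_j\big(\varphi_j(2^jt)-\varphi_j(0)W_{2N}(t)\big).
\]
Since $f(0)=0$, we have $f=\sum_if_{N,i}$. Up to a fixed constant factor, $2^{i(q-1)}f_{N,i}$ is an $(N,2^{iq})$-block. By \eqref{blocks},
\[
\Big\|\sum_N(m\pi_N)(\Phi)\Big\|_{M_p}\lesssim\sum_{i\ge0}(1+iq)\,2^{-i(q-1)+iq\gamma_p}.
\]
The series converges because $\gamma_p<1-\frac1q$.
\end{proof}

\section{The cases of the circle and the sphere}\label{sec:circle}

\subsection{Radial Fourier multipliers}

The function $\Phi(a,b)=|a-b|^2-1$ on $\R^2\times\R^2$ satisfies \eqref{curv}, and $m(\Phi)$ vanishes for $|a-b|>2$. Cut $\R^2$ into unit squares. Then $m(\Phi)$ is supported on finitely many block diagonals, and the blocks on each diagonal are translates of one another. Theorem \ref{thm:main} therefore gives $\|m(\Phi)\|_{M_p}\lesssim\|m\|_{V_q}$.

We use Fourier--Schur transference (\cite{NR,CdS}, see also \cite[Section 1]{LS}) in the following form. If $\mu$ is bounded and continuous on $\R^2$, then its norm as a Fourier multiplier on $L^p(\R^2)$ is at most $\|\mu(a-b)\|_{M_p}$. The functions $m(1-W_N)$ are continuous, have $V_q$-norm $\lesssim\|m\|_{V_q}$, and converge boundedly to $m$. Consequently, for $p,q$ as in Theorem \ref{thm:main},
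\begin{equation}\label{Fourier}
\big\|\big(m(|\xi|^2-1)\hat f\,\big)^\vee\big\|_{L^p(\R^2)}\lesssim\|m\|_{V_q}\|f\|_{L^p(\R^2)} .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:radial}]
We have $v_j(m)\lesssim1/j$, so \eqref{Fourier} applies with $q=2$. The symbol $\mu(\xi)=m(|\xi|^2-1)$ is continuous off the unit circle. On each side of the circle, and arbitrarily close to it, $\mu$ takes every value of modulus one. So no change on a null set makes it continuous.

Let $(r_n)$ be a dense sequence of distinct positive numbers. The series $\sum_n2^{-n}\mu(\xi/r_n)$ converges uniformly and in multiplier norm. All its terms except the $n$-th are continuous on $|\xi|=r_n$. The sum therefore has a discontinuity of the same kind on each of these circles.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LP}]
The functions $\sum_{n\ge0}\pm\pi_{2^n}$ satisfy $v_j\lesssim1/j$, uniformly in the signs. By \eqref{Fourier} and Khintchine's inequality, the square function is bounded on $L^p$ and on $L^{p'}$. The reverse estimate follows by duality and density from the identity $\langle f,g\rangle=\sum_{|n-n'|\le2}\langle P_nf,P_{n'}g\rangle$, valid for $f,g\in L^2$.
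\end{proof}

\subsection{Spherical Schur multipliers}

The function $\Phi(a,b)=\langle a,b\rangle$ on $\mathbb S^2\times\mathbb S^2$ satisfies \eqref{curv}. Indeed, at a zero both gradients are unit vectors, and the vectors $e,e'$ in the proof of Lemma \ref{lem:curv} are $\pm a\times b$. We may take $\omega=1$ in Theorem \ref{thm:main}.

\begin{corollary}
With $m$ as in Corollary \ref{cor:radial}, the discontinuous symbol $m(\langle a,b\rangle)$ on $\mathbb S^2\times\mathbb S^2$ is a completely bounded Schur multiplier on $S^p$ for $\frac43\le p\le4$.
\end{corollary}

For $p>4$, by contrast, multipliers of this form satisfy a H\"older estimate at $\langle a,b\rangle=0$. This estimate is the basis of the results on $SL_3(\R)$ in \cite{LS}.

\section{Discussions}\label{sec:disc}

\subsection{Counterexamples}\label{sec:counter}

\begin{enumerate}
\item The range $\frac43\le p\le4$ cannot be enlarged, for a classical reason. Let $\mu$ be a radial multiplier on $L^p(\R^2)$ with $p<\frac43$. After multiplication by a smooth radial cutoff, it is the Fourier transform of a radial function in $L^p$. The Bessel function satisfies $|J_0(r)|\lesssim(1+r)^{-1/2}$, and $(1+|x|)^{-1/2}$ belongs to $L^{p'}(\R^2)$. By dominated convergence, $\mu$ is continuous away from the origin. The case $p>4$ follows by duality. Thus the question of \cite{dlS} has a positive answer in the plane exactly when $p\notin[\frac43,4]$.

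\item The relation between $p$ and $q$ cannot be improved, except possibly at the endpoint. We use a known lower bound, which comes from Fefferman's argument \cite{Fe71,Co77} applied to the Besicovitch sets of \cite{Ke}. For a nonzero $\psi\ge0$ in $C_c^\infty((\frac12,1))$, the multiplier $\psi(2^j(|\xi|^2-1))$ has norm $\gtrsim j^{|\frac1p-\frac12|}$ on $L^p(\R^2)$. On the other hand, $\|\psi(2^j\cdot)\|_{V_q}\simeq j^{1-\frac1q}$. So \eqref{Fourier} requires $|\frac1p-\frac12|\le1-\frac1q$. In particular, the condition with $q=1$ is insufficient for every $p\ne2$.

\item The definition of $v_j(m)$ compares the values of $m$ on the two sides of $0$. This cannot be omitted, since otherwise the disc multiplier would be bounded.
\end{enumerate}

\subsection{Open questions}

We do not know whether Theorem \ref{thm:main} holds when $0<|\frac1p-\frac12|=1-\frac1q\le\frac14$. Our proof uses dimension two through Lemma \ref{lem:curv}. It leaves open whether the symbol of Corollary \ref{cor:radial} is bounded on $L^p(\R^d)$ for some $p\ne2$ when $d\ge3$. By \cite{dlS}, this would imply a form of the Kakeya conjecture in $\R^d$.

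\end{document}
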